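# The optimal Lipschitz Baumgartner axiom, and Baumgartner's axiom with $\mathfrak p=\aleph_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Switzer introduced four Lipschitz variants of Baumgartner's axiom BA and stated that they are consistent. We show that three of them are refutable in ZFC, and we determine how much injectivity can be retained. The resulting axiom implies the fourth variant and follows from OCA together with $\mathfrak p>\aleph_1$, but not from Martin's axiom. Our main theorem is that a ccc forcing makes it hold together with BA and $\mathfrak p=\aleph_1$. In particular BA does not imply $\mathfrak p>\aleph_1$, which answers a question going back to Steprāns and Watson (1987).

## 1. Introduction

A set is *$\aleph_1$-dense* if it meets every nonempty open set in exactly $\aleph_1$ points. BA says that any two $\aleph_1$-dense subsets of $\mathbb R$ are order isomorphic. For $x,y\in\omega^\omega$, let $\Delta(x,y)$ be the first place where they differ, with $\Delta(x,x)=\infty$. A map between subsets of $\omega^\omega$ is *Lipschitz* if $\Delta(fx,fy)\ge\Delta(x,y)$.

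### Previous work

Baumgartner [B] proved BA consistent, and Avraham and Shelah [AS] showed that it does not follow from $\mathsf{MA}_{\aleph_1}$. Todorčević [T] proved that BA implies $\mathfrak b>\aleph_1$. Whether BA implies $\mathfrak p>\aleph_1$ has been open since Steprāns and Watson [SW]; see [S2, Question 1]. Switzer [S3] showed that the known methods of forcing BA fill towers.

Kunen [K] proved from PFA that, for $\aleph_1$-dense $A,B\subseteq\mathbb R$, some increasing Lipschitz function maps an $\aleph_1$-dense subset $A^*\subseteq A$ onto $B$. He asked whether one can take $A^*=A$.

Switzer [S1] introduced the following assertions about all $\aleph_1$-dense subsets $A,B$ of the indicated space.

- $\mathsf{BA}_{\rm Lip}(2^\omega)$ and $\mathsf{BA}_{\rm Lip}(\omega^\omega)$: some Lipschitz map injects $A$ into $B$.
- $\overline{\mathsf{BA}}_{\rm Lip}(\omega^\omega)$: some Lipschitz map bijects $A$ onto $B$.
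- $\overline{\mathsf{BA}}_{\rm Lip}(2^\omega)$: there are Lipschitz maps $f_n:2^\omega\to2^\omega$ with $B=\bigcup_n f_n[A]$.

The main theorem of [S1] states that these can be forced by ccc forcing and follow from PFA.

### New results

That theorem must be corrected before it can be strengthened.

**Theorem A (ZFC).** *Let $Z$ be $2^\omega$, $\omega^\omega$ or $\mathbb R$. There are $\aleph_1$-dense $A,B\subseteq Z$ such that, for every nonempty open $U$, every Hölder map $A\cap U\to B$ is constant on an uncountable set.*

So the first three axioms are false, and Kunen's question has a negative answer. (The induction in [S1, Lemma 4.1] deletes a pair from a condition, and thereby leaves the dense set to which the argument was restricted.) We replace those axioms by the following.

> **LB.** For all $\aleph_1$-dense $A,B\subseteq\omega^\omega$ and every countable dense $D\subseteq B$, there is a Lipschitz $f:\omega^\omega\to\omega^\omega$ such that $f[A]=B$ and every point of $B\setminus D$ has exactly one preimage in $A$.

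The exceptional set is optimal. For the sets of Theorem A and any Lipschitz $f$ with $f[A]=B$, the points with uncountably many preimages in $A$ are dense. Our main result is the following.

**Theorem B.** *Assume CH and $2^{\aleph_1}=\aleph_2$. Some ccc poset forces $\mathsf{LB}+\mathsf{BA}+\mathfrak p=\aleph_1$.*

We also locate LB among the usual axioms. Recall the two open coloring axioms, both consequences of PFA. The axiom $\mathsf{OCA}_T$ [T] says that an open graph on a separable metric space is countably chromatic or has an uncountable clique. The axiom $\mathsf{OCA}_{ARS}$ [ARS] says that if the pairs from a separable metric space of size $\aleph_1$ are partitioned into two open sets, then the space is a countable union of homogeneous sets.

**Theorem C.**

1. *LB implies $\overline{\mathsf{BA}}_{\rm Lip}(2^\omega)$.*
2. *LB follows from $\mathfrak p>\aleph_1$ together with either open coloring axiom. In particular it follows from PFA.*
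3. *$\mathsf{MA}+2^{\aleph_0}=\aleph_2$ is consistent with the failure of $\overline{\mathsf{BA}}_{\rm Lip}(2^\omega)$.*

Thus Switzer's fourth axiom is consistent, does not imply $\mathfrak p>\aleph_1$, and does not follow from $\mathsf{MA}_{\aleph_1}$. This answers Questions 3 and 4 of [S1] for the surviving axiom. Notaro [N] constructed a model of $\mathsf{MA}_{\aleph_1}+\mathsf{OCA}_T+\neg\mathsf{BA}$, so LB does not imply BA. We do not decide whether BA implies LB.

## 2. Proof of Theorem A

We code countable initial segments by single reals, in the spirit of Kubiś–Vejnar [KV] and Kunen [K].

Fix distinct $x_\alpha\in2^\omega$ for $\alpha<\omega_1$, and surjections $e_\beta:\omega\to\beta+1$ for $\beta<\omega_1$. Fix a pairing bijection with $\langle n,k\rangle<(k+1)^2$ whenever $n\le k$. Define $a_\alpha,b_\beta\in2^\omega$ by
$$a_\alpha(k^3)=x_\alpha(k),\qquad b_\beta(\langle n,k\rangle)=x_{e_\beta(n)}(k),$$
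with $a_\alpha$ zero off the cubes. The $a_\alpha$ are distinct. So are the $b_\beta$, since $b_\beta$ determines $\{x_\alpha:\alpha\le\beta\}$.

Choose embeddings $j_i:2^\omega\to Z$ ($i<\omega$) so that every nonempty open set contains the range of one of them. In the sequence spaces use the maps $x\mapsto s^\frown x$. In $\mathbb R$ use affine copies of the middle-thirds embedding. Put
$$A=\{j_i(a_\alpha):i<\omega,\ \alpha<\omega_1\},\qquad B=\{j_i(b_\beta):i<\omega,\ \beta<\omega_1\}.$$

Let $f:A\cap U\to B$ be Hölder with exponent $\varepsilon>0$, and fix $i$ with $\operatorname{ran}j_i\subseteq U$. There are $i'$, a stationary set $S$ and $g:S\to\omega_1$ with $f(j_i(a_\alpha))=j_{i'}(b_{g(\alpha)})$ for $\alpha\in S$. For some constant $L$,
$$\Delta(b_{g(\alpha)},b_{g(\alpha')})\ge\varepsilon\,\Delta(a_\alpha,a_{\alpha'})-L\qquad(\alpha,\alpha'\in S).\tag{1}$$

Suppose $g(\alpha)\ge\alpha$ for uncountably many $\alpha$. Then for some $n$, uncountably many $\alpha$ satisfy $e_{g(\alpha)}(n)=\alpha$. Among these are distinct $\alpha,\alpha'$ with $k=\Delta(x_\alpha,x_{\alpha'})$ arbitrarily large. For $k\ge n$, the left side of (1) is at most $\langle n,k\rangle<(k+1)^2$, while the right side is $\varepsilon k^3-L$. This is impossible for large $k$.

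So $g$ is regressive on a stationary set. By Fodor's lemma it is constant on an uncountable set, and hence so is $f$. ∎

## 3. Two open graphs

We use two open, symmetric, irreflexive relations $\Gamma$ on Polish spaces $W$.

- The *order graph* has $W=\mathbb R^2$. Points $(x,y)$ and $(x',y')$ are adjacent if $(x-x')(y-y')>0$.
- The *Lipschitz graph* has $W=\omega^\omega\times\omega^\omega\times2$. Points $(x,y,i)$ and $(x',y',i')$ are adjacent if $x\ne x'$, $\Delta(x,x')\le\Delta(y,y')$, and, in case $i=i'=1$, also $y\neq y'$. We call $i$ the *tag*.

For $E\subseteq W$, let $\mathrm{Cl}(E)$ be the poset of finite cliques contained in $E$, ordered by reverse inclusion.

Fix an instance $(A,B)$ of BA or an instance $(A,B,D)$ of LB. In the first case, call $E\subseteq A\times B$ *adequate* if its sections at all $a\in A$ and at all $b\in B$ are dense in $\mathbb R$. In the second case, call $E$ *adequate* if
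$$E=(A\times D\times\{0\})\cup(E'\times\{1\}),\qquad E'\subseteq A\times(B\setminus D),$$
and for all $b\in B\setminus D$ and $m<\omega$ there is $(a,b)\in E'$ with $a(0)=m$.

For $a\in A$, let $L_a$ be the set of points of $W$ with first coordinate $a$. For $b\in B$, let $L^b$ be the set of points with second coordinate $b$; in the Lipschitz case we also require tag $0$ if $b\in D$, and tag $1$ otherwise. Call these sets *lines*, and call the lines $L^d$ with $d\in D$ *exceptional*. A clique has at most one point on each nonexceptional line.

A clique in an adequate set that meets every line is the graph of a map $A\to B$ as required by the instance. In the Lipschitz case, this map extends to $\omega^\omega$ because $A$ is dense.

**Lemma 1.** *Let $E$ be adequate and let $H\subseteq W$ be a finite clique, not necessarily contained in $E$. If a line $L$ is exceptional or disjoint from $H$, then some point of $E\cap L$ is adjacent to every point of $H$.*

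*Proof.* The order case follows from the density of the sections. Consider the Lipschitz case, with $H\neq\emptyset$.

For $L=L^b$, take a point of $E\cap L$ whose first coordinate starts with a digit different from $x(0)$ for all $(x,y,i)\in H$.

For $L=L_a$, choose $(x,y,i)\in H$ maximizing $m=\Delta(a,x)$, and choose $d\in D$ with $\Delta(d,y)\ge m$. For any $(x',y',i')\in H$,
$$\Delta(d,y')\ge\min\{m,\Delta(x,x')\}\ge\Delta(a,x').$$
So $(a,d,0)$ works. ∎

The next lemma is Baumgartner's closure argument [B], in a form close to that in [K].

**Lemma 2 (CH).** *Every instance has an adequate $E$ such that $\mathrm{Cl}(E)$ is ccc.*

*Proof.* Adequacy consists of $\aleph_1$ requirements, each indexed by a point together with a rational interval or a digit. A requirement asks for a pair with one *prescribed* coordinate, and leaves uncountably many choices for the other, *free*, coordinate.

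List the requirements in type $\omega_1$. Recursively choose increasing countable $M_\alpha\prec H(\aleph_2)$ and a point $z_\alpha\in W$ meeting the $\alpha$th requirement. Arrange that $M_\alpha$ contains all earlier $z_\beta$ and the prescribed coordinate of $z_\alpha$, but not its free coordinate. By CH we can also arrange that every real belongs to some $M_\alpha$. Each real is then a coordinate of only countably many $z_\alpha$. Let $E$ consist of the $z_\alpha$, together with $A\times D\times\{0\}$ in the Lipschitz case.

*Claim.* Every uncountable family $\mathcal F$ of pairwise disjoint tuples $(z_{\alpha_1},\dots,z_{\alpha_n})$, with $\alpha_1<\dots<\alpha_n$, has two members that are adjacent in every position.

We induct on $n$. Let $K$ be the closure of $\mathcal F$ in $W^n$. For all but countably many tuples, $K\in M_{\alpha_n}$. For such a tuple, consider the set of values that can replace the free coordinate of $z_{\alpha_n}$ without leaving $K$. This set is an element of $M_{\alpha_n}$ but not a subset of it, so it is uncountable.

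Thin out so that the last free coordinate is always on the same side, the last prescribed coordinates are distinct, and all these sets of values meet two fixed disjoint basic open sets $I_0,I_1$. In the order case these are rational intervals. In the Lipschitz case they are cylinders of a common length $k$, and we also make the last prescribed coordinates agree below $k$.

Choose two remaining tuples that are adjacent in the first $n-1$ positions. Replace their last free coordinates by values in $I_0$ and $I_1$, in the appropriate order. This gives two points of $K$ that are adjacent in every position. Since $\Gamma$ is open, $\mathcal F$ has two such members, and the claim follows.

Now take uncountably many finite cliques in $E$. Thin them to a uniformly enumerated $\Delta$-system in which corresponding points lie in the same basic open sets, chosen small enough to witness all adjacencies within a clique. Also arrange that corresponding points of tag $0$ have the same second coordinate. Two of the cliques are then compatible as soon as their corresponding non-root points of the form $z_\alpha$ are adjacent. The claim provides two such cliques. ∎

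## 4. Forcing with phantom points

We enlarge $\mathrm{Cl}(E)$ by allowing a condition to reserve room for generic points that need not lie in $E$. This is the device that will preserve a tower. It is motivated by the theorem of Judah and Shelah [JS] that Martin's axiom for Suslin ccc posets does not imply $\mathfrak p>\aleph_1$.

Fix one of the two graphs, with its usual complete metric. A *cell* is a rational open rectangle in the order case, and a set $[s]\times[t]\times\{i\}$ in the Lipschitz case. A *box* of arity $k\ge0$ is a product $U_1\times\dots\times U_k$ of cells with $U_i\times U_j\subseteq\Gamma$ for $i\ne j$.

Boxes $U,V$ are *related*, written $U\sim V$, if $U\times V$ is a box. This relation passes to sub-boxes, and the box of arity $0$ is related to every box. We identify boxes with their finite codes. All these notions are absolute.

A *scheme* is a family $\sigma=\langle\sigma_t:t\in2^{<\omega}\rangle$ of boxes of one arity such that
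$$\overline{\sigma_{t^\frown i}}\subseteq\sigma_t,\qquad \operatorname{diam}\sigma_{t^\frown i}\le2^{-|t|},\qquad \sigma_{t^\frown0}\sim\sigma_{t^\frown1}.$$
It *starts with* $\sigma_\emptyset$. Put $K_\sigma=\bigcap_n\bigcup_{|t|=n}\sigma_t$. Every $\sigma_t$ meets $K_\sigma$, and every box meeting $K_\sigma$ contains some $\sigma_t$. Entries of distinct tuples in $K_\sigma$ are adjacent.

Given $E\subseteq W$, we have two kinds of *objects* $o$, each with an associated set $K_o$:

- the points $e\in E$, with $K_e=\{e\}$;
- the *phantoms* $(\sigma,n)$, where $\sigma$ is any scheme and $n<\omega$, with $K_{(\sigma,n)}=K_\sigma$.

**Definition.** A condition of $Q(E)$ is a finite function $u$ on objects such that each $u(o)$ is a box meeting $K_o$, and $u(o)\sim u(o')$ for $o\ne o'$. We put $u'\le u$ if $\operatorname{dom}u'\supseteq\operatorname{dom}u$ and $u'(o)\subseteq u(o)$ for all $o\in\operatorname{dom}u$.

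Fix a well-order of the objects. For a condition $w$, let $\Pi w$ be the product of its boxes, and let $K_w$ be the product of the sets $K_o$ for $o\in\operatorname{dom}w$, both taken in this order. If a box $V\subseteq\Pi w$ meets $K_w$, let $w|V$ be the condition with the same domain as $w$ and product $V$.

**Lemma 3.** *Suppose $\mathrm{Cl}(E)$ is ccc.*

*(a) $Q(E)$ is ccc.*

*(b) If $E$ is adequate, then $Q(E)$ adds a clique in $E$ meeting every line.*

*(c) Let $J$ be uncountable, and let $w_\gamma$ ($\gamma\in J$) be conditions with pairwise disjoint domains and $\Pi w_\gamma=U$. Then there is a scheme starting with $U$, each of whose boxes meets some $K_{w_\gamma}$.*

*Proof.* (a) Take uncountably many conditions. Thin out so that their domains form a uniformly enumerated $\Delta$-system, in which corresponding objects are of the same kind and carry the same box. For each non-root phantom $o=(\sigma,n)$ of a condition $u$, choose $t$ with $\sigma_t\subseteq u(o)$. Thin out so that the pair $(\sigma_{t^\frown0},\sigma_{t^\frown1})$ depends only on the position of $o$.

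Since $\mathrm{Cl}(E)$ is ccc, there are two conditions whose points from $E$ together form a clique. Shrink the cells around these points until they are pairwise related. Shrink the non-root phantom boxes to $\sigma_{t^\frown0}$ in the first condition, and to $\sigma_{t^\frown1}$ in the second. The union is a common extension.

(b) The points of $E$ occurring in the generic filter form a clique. Let $u$ be a condition, and let $L$ be a line containing no point of $E\cap\operatorname{dom}u$. For each phantom $o\in\operatorname{dom}u$, choose a tuple in $K_o\cap u(o)$. If $L$ is nonexceptional, at most one tuple of $K_o$ has an entry on $L$, so we can choose a tuple with no such entry.

The entries of the chosen tuples and the points of $E\cap\operatorname{dom}u$ form a finite clique $H$. Lemma 1 gives $e\in E\cap L$ adjacent to all of $H$. By openness we can shrink the boxes of $u$ around the chosen points and add $e$ to the domain.

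(c) After discarding countably many indices, every box meeting some $K_{w_\gamma}$ meets $K_{w_\gamma}$ for uncountably many $\gamma$. Suppose $\sigma_t$ is such a box. By (a), there are $\gamma\neq\gamma'$ with $w_\gamma|\sigma_t$ and $w_{\gamma'}|\sigma_t$ compatible. Their domains are disjoint, so a common extension gives two related sub-boxes of $\sigma_t$, meeting $K_{w_\gamma}$ and $K_{w_{\gamma'}}$ respectively. Shrink them around points of these sets to obtain $\sigma_{t^\frown0}$ and $\sigma_{t^\frown1}$. ∎

## 5. Preserving a tower

Assume CH in the ground model $\mathbf V$.

Let $P_1$ be Hechler's forcing for adding a tower [H]. A condition $p$ consists of $n^p<\omega$, a finite set $F^p\subseteq\omega_1$, and sets $s^p_\alpha\subseteq n^p$ for $\alpha\in F^p$. We put $q\le p$ if $n^q\ge n^p$, $F^q\supseteq F^p$, $s^q_\alpha\cap n^p=s^p_\alpha$ for $\alpha\in F^p$, and
$$s^q_\beta\setminus n^p\subseteq s^q_\alpha\qquad\text{for }\alpha<\beta\text{ in }F^p.$$
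Conditions with the same $n$ that agree on their common indices are compatible, so $P_1$ is ccc. It adds a $\subseteq^*$-decreasing sequence of infinite sets $T_\alpha=\bigcup_{p\in G}s^p_\alpha$, for $\alpha<\omega_1$.

Continue with a finite support iteration $\langle P_\xi:1\le\xi\le\omega_2\rangle$ whose iterands are $\dot Q_\xi=Q(\dot E_\xi)$. At each stage one of the two graphs is specified in $\mathbf V$, and $P_\xi$ forces that $\mathrm{Cl}(\dot E_\xi)$ is ccc. The schemes used in $\dot Q_\xi$ are all those of the extension by $P_\xi$.

Inductively, for $\xi<\omega_2$ the poset $P_\xi$ is ccc, has a dense set of size $\aleph_1$, and forces CH. We may therefore identify the objects of $\dot Q_\xi$ with the countable ordinals. We use only the dense set of conditions $p$ in which each $p(\zeta)$, for $\zeta\geq1$, is an actual finite function from $\omega_1$ to boxes, with $p{\restriction}\zeta\Vdash p(\zeta)\in\dot Q_\zeta$. On these conditions the order is coordinatewise. The symbols $n^p,F^p,s^p_\alpha$ refer to the first coordinate.

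**Theorem 4.** *Every such iteration forces that $\langle T_\alpha:\alpha<\omega_1\rangle$ has no infinite pseudointersection.*

The proof extends two stationary families of conditions, keeping them compatible with each other while their approximations to certain tower sets stay disjoint.

Every real appears at an intermediate stage, so it suffices to treat $P_\lambda$ for a fixed $1\le\lambda<\omega_2$. Fix a continuous increasing chain $\langle N_\delta:\delta<\omega_1\rangle$ of countable elementary submodels of $H(\aleph_2)$ whose union includes $\omega_1\cup\lambda\cup P_\lambda$. Let $C$ be the club of those $\delta$ with $N_\delta\cap\omega_1=\delta$.

We use pressing down in the following form: a function on a stationary set with $h(\delta)\in N_\delta$ is constant on a stationary set.

### 5.1 Types and pairs

Let $1\le\xi\le\lambda$, $p\in P_\xi$ and $\delta\in C\cap F^p$. The *type* $\operatorname{tp}_\delta(p)$ records:

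- the number $n^p$, the *tower root* $\langle s^p_\alpha:\alpha\in F^p\cap\delta\rangle$, and the *marked set* $s^p_\delta$;
- for each $\zeta\in N_\delta$ with $\zeta\ge1$ and $p(\zeta)\ne\emptyset$, the coordinate $\zeta$, the *root* $p(\zeta){\restriction}\delta$, and the *moving box* $\Pi\big(p(\zeta){\restriction}[\delta,\omega_1)\big)$.

The type is a finite object belonging to $N_\delta$. It does not record $\delta$.

Two types *match* if the following hold.

1. They have the same $n$, their tower roots agree on common indices, and their marked sets are **disjoint**.
2. Suppose $\zeta$ is recorded in both, with roots $r,r'$ and moving boxes $U,U'$. Then $r(\nu)$ and $r'(\nu)$ are comparable under inclusion whenever both are defined. Moreover $U$, $U'$ and the values of $r\wedge r'$ are pairwise related.

Here $r\wedge r'$ is defined on the union of the two domains, and takes the smaller box on their intersection.

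A *side* is a sequence $X=\langle p_\delta:\delta\in S\rangle$, with $S\subseteq C$ stationary, such that $\operatorname{tp}_\delta(p_\delta)$ has a constant value $\operatorname{tp}X$. We write $X'\le X$ if $X'$ is a side obtained by shrinking $S$ and extending the conditions. A *pair* consists of two sides with matching types.

**Lemma 5.**

*(a) If $Y$ is a side, $\operatorname{tp}Y\in N_\delta$, and $\operatorname{tp}_\delta(p)$ matches $\operatorname{tp}Y$, then $p$ is compatible with some member of $Y$.*

*(b) Suppose $\beta<\gamma$ lie in $C\cap F^q$ and $s^q_\gamma\subseteq s^q_\beta$. If a type $\tau\in N_\beta$ matches $\operatorname{tp}_\beta(q)$, then it matches $\operatorname{tp}_\gamma(q)$.*

*Proof.* (a) Take a member $q_\gamma$ of $Y$ with $p\in N_\gamma$. Any tower index or coordinate used by both conditions lies in $N_\gamma$. It is therefore recorded in $\operatorname{tp}Y$, hence lies in $N_\delta$, hence is recorded in $\operatorname{tp}_\delta(p)$. The same holds for an object used by both conditions at a given coordinate.

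By matching, we can take the union of the tower parts, and $p(\zeta)\wedge q_\gamma(\zeta)$ at each other coordinate, and the resulting boxes are pairwise related. Each box is forced to meet the appropriate $K_o$ by either $p{\restriction}\zeta$ or $q_\gamma{\restriction}\zeta$. By induction on $\zeta$, the result is a common extension.

(b) The marked set only shrinks. The newly recorded tower indices and coordinates lie outside $N_\beta$, so they do not occur in $\tau$. At a coordinate recorded in $\tau$, some factors of the moving box of $q$ become values of its root, at objects not occurring in $\tau$. The relatedness requirements are unchanged. ∎

### 5.2 The extension lemma

From now on a pair is written $X=\langle p_\delta:\delta\in S\rangle$, $Y=\langle q_\gamma:\gamma\in S'\rangle$.

**Lemma 6.** *The following holds for each $1\le\xi\le\lambda$.*

$(*)_\xi$ *Let $(X,Y)$ be a pair in $P_\xi$, and let $\mathcal D_\delta$ be open and dense below $p_\delta$ for each $\delta\in S$. Then there is a pair $(X',Y')\le(X,Y)$ such that each member $p'_\delta$ of $X'$ lies in $\mathcal D_\delta$.*

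Matching is symmetric, so the roles of $X$ and $Y$ can be exchanged. Before proving Lemma 6, we derive a consequence of $(*)_\xi$ that is needed at stage $\xi+1$. Its point is that a single index survives infinitely many extensions.

**Lemma 7.** *Assume $(*)_\xi$, and let $(X,Y)$ be a pair in $P_\xi$. For $n<\omega$, let $\mathcal D^n_\delta$ and $\mathcal E^n_\gamma$ be open and dense below $p_\delta$ and $q_\gamma$ respectively. Suppose that, for each $n$ and $\gamma$, every element of $\mathcal E^n_\gamma$ is labelled by a box.*

*Then there are pairs $(X,Y)\ge(X_0,Y_0)\ge(X_1,Y_1)\ge\cdots$, boxes $V_n$, and one ordinal $\delta$ that is an index of every $X_n$, such that for all $n$:*

- *$\operatorname{tp}Y_n\in N_\delta$, and the member of $X_n$ with index $\delta$ lies in $\mathcal D^n_\delta$;*
- *for every index $\gamma$ of $Y_n$, the corresponding member lies in $\mathcal E^n_\gamma$ and has label $V_n$.*

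*Proof.* We build a tree of pairs with root $(X,Y)$. A *code* is a triple $(\tau,\tau',V)$ consisting of two matching types and a box.

Given a node at height $n$ and a code, consider all indices $\delta$ of the first side whose condition has an extension $p\in\mathcal D^n_\delta$ with $\operatorname{tp}_\delta(p)=\tau$. Consider also all indices $\gamma$ of the second side whose condition has an extension $q\in\mathcal E^n_\gamma$ with $\operatorname{tp}_\gamma(q)=\tau'$ and label $V$. If both sets are stationary, choose one such extension for every index in them. The resulting pair is the successor of the node with that code.

Call an index $\delta$ of the first side *bad* for the node if it is not a first-side index of any successor whose code lies in $N_\delta$. The bad indices form a nonstationary set. Otherwise, restrict the first side to them, apply $(*)_\xi$ once for each side, and thin the second side to make its label constant. The resulting code has a successor containing stationarily many bad indices. For a large enough such index $\delta$ the code lies in $N_\delta$, a contradiction.

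Nodes are determined by finite sequences of codes. By pressing down, only nonstationarily many $\delta$ are bad for some node whose sequence of codes lies in $N_\delta$. Choose $\delta\in S$ outside this set. We can then follow an infinite branch that uses codes from $N_\delta$ and retains the index $\delta$. ∎

*Proof of Lemma 6.* It suffices to prove the following statement for all data as in $(*)_\xi$.

$(**)_\xi$ *There are $\delta\in S$, $\gamma\in S'$, $p\le p_\delta$ and $q\le q_\gamma$ such that $p\in\mathcal D_\delta$ and $\operatorname{tp}_\delta(p)$ matches $\operatorname{tp}_\gamma(q)$.*

To see this, let $S_\tau$ be the set of $\delta\in S$ for which $p_\delta$ has an extension $p\in\mathcal D_\delta$ with $\operatorname{tp}_\delta(p)=\tau$. By pressing down, the union of the nonstationary sets $S_\tau$ is nonstationary. Remove it from $S$. Do the same for $Y$, using arbitrary extensions. The two types supplied by $(**)_\xi$ for the smaller pair are then each realized on a stationary set, which gives $(*)_\xi$.

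We now induct on $\xi$.

**The case $\xi=1$.** Choose $\delta\in S$ with $\operatorname{tp}Y\in N_\delta$, and any $\gamma\in S'$. Add the tower root of $Y$ to $p_\delta$, and extend the result to $p\in\mathcal D_\delta$. Define $q$ by $n^q=n^p$, $F^q=F^{q_\gamma}$ and
$$s^q_\alpha=s^p_\alpha\quad(\alpha<\gamma),\qquad s^q_\alpha=s^{q_\gamma}_\alpha\quad(\alpha\ge\gamma).$$
Then $q\le q_\gamma$, and the tower roots agree. The marked set of $q$ has acquired no new elements, so it is disjoint from that of $p$.

**Limit $\xi$.** Choose $1\le\eta<\xi$ above all coordinates recorded in either type. Apply $(**)_\eta$ to the restrictions of $X$ and $Y$, with the sets
$$\{p{\restriction}\eta:p\in\mathcal D_\delta,\ p\le p_\delta\},$$
which are open and dense below $p_\delta{\restriction}\eta$. Complete the first resulting condition to some $p\in\mathcal D_\delta$ below $p_\delta$. Complete the second by appending $q_\gamma{\restriction}[\eta,\xi)$. The second type records no coordinate $\ge\eta$, so the types still match.

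**From $\xi$ to $\xi+1$.** Let $(X,Y)$ be a pair in $P_{\xi+1}$. Intersecting the index sets with a club, we may assume that $\xi$ and both types lie in $N_\delta$ for all $\delta\in S\cup S'$, and that $q_\gamma\in N_{\gamma'}$ for $\gamma<\gamma'$ in $S'$. Write
$$q_\gamma(\xi)=r\cup w_\gamma,\qquad r=q_\gamma(\xi){\restriction}\gamma,\qquad w_\gamma=q_\gamma(\xi){\restriction}[\gamma,\omega_1).$$
Neither $r$ nor $U=\Pi w_\gamma$ depends on $\gamma$, and the $w_\gamma$ have pairwise disjoint domains. Empty functions are allowed.

*Step 1: the second side produces schemes.* Let $\beta<\gamma$ be in $S'$. Let $q^\beta_\gamma$ be $q_\gamma{\restriction}\xi$ with the new tower index $\beta$ added and given the set $s^{q_\gamma}_\gamma$. Since $\operatorname{tp}Y\in N_\beta$,
$$\operatorname{tp}_\beta(q^\beta_\gamma)=\operatorname{tp}_\gamma(q_\gamma{\restriction}\xi).\tag{2}$$
By the definition of the tower order,
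$$q\le q^\beta_\gamma\ \Longrightarrow\ s^q_\gamma\subseteq s^q_\beta.\tag{3}$$

Let $\dot J_\beta$ name the set $\{\gamma\in S':\gamma>\beta,\ q^\beta_\gamma\in\dot G\}$. By the ccc, there is a countable ordinal that is forced to bound $\dot J_\beta$ whenever $\dot J_\beta$ is countable. For $\gamma$ above that ordinal, $q^\beta_\gamma$ forces $\dot J_\beta$ to be uncountable. Let $\bar q_\beta$ be one such condition. By (2), $\bar Y=\langle\bar q_\beta:\beta\in S'\rangle$ is a side and $(X{\restriction}\xi,\bar Y)$ is a pair.

By Lemma 3(c), there is a $P_\xi$-name $\dot\sigma^\beta$ that $\bar q_\beta$ forces to be a scheme starting with $U$, each of whose boxes meets $K_{w_\gamma}$ for some $\gamma\in\dot J_\beta$.

Enumerate $2^{<\omega}$ as $\{t_n:n<\omega\}$. Let $\mathcal E^n_\beta$ consist of those $q\le\bar q_\beta$ for which there are a box $V$ and $\gamma\in S'$ above $\beta$ with
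$$q\le q^\beta_\gamma\quad\text{and}\quad q\Vdash\text{“}\dot\sigma^\beta_{t_n}=V\text{ and }V\text{ meets }K_{w_\gamma}\text{”}.\tag{4}$$
This set is open and dense below $\bar q_\beta$. Label $q$ by $V$.

*Step 2: the first side leaves room in every scheme.* For $\delta\in S$ and a box $V$, put
$$O_\delta(V)=\{p{\restriction}\xi:\ p\in\mathcal D_\delta,\ p\le p_\delta,\ p(\xi)\le r,\text{ and every value of }p(\xi)\text{ is related to }V\}.$$
This is an open subset of $P_\xi$. Let $G\subseteq P_\xi$ be generic with $p_\delta{\restriction}\xi\in G$. Call $V$ *good* if $G$ meets $O_\delta(V)$.

*Claim.* In $\mathbf V[G]$, if $r\in Q_\xi$, then every scheme $\sigma$ starting with $U$ has a good box.

By matching, $u=p_\delta(\xi)\wedge r$ is a condition whose values are all related to $U$. Extend $u$ by an unused phantom $o$ for $\sigma$, with box $U$. The set
$$\{p(\xi):p\in\mathcal D_\delta,\ p\le p_\delta,\ p{\restriction}\xi\in G\}$$
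is open and dense below $p_\delta(\xi)$, so it contains a further extension $u'$. Choose $t$ with $\sigma_t\subseteq u'(o)$, and shrink the box of $o$ to $\sigma_{t^\frown0}$. Every value of the resulting condition is related to $\sigma_{t^\frown1}$. So $\sigma_{t^\frown1}$ is good, proving the claim.

Thus, if $r\in Q_\xi$, the tree of finite partial schemes $\langle\sigma_t:|t|\le k\rangle$ that start with $U$ and have no good box is well-founded. Let $\dot\rho_\delta$ name its rank function in this case, and the empty function otherwise.

Let $\langle\mathcal D^n_\delta:n<\omega\rangle$ enumerate the following countably many sets, each open and dense below $p_\delta{\restriction}\xi$:

- the conditions deciding whether $r\in\dot Q_\xi$;
- for each box $V$, the conditions that lie in $O_\delta(V)$ or force that $V$ is not good;
- for each finite partial scheme, the conditions deciding whether $\dot\rho_\delta$ is defined at it and, if so, deciding the value.

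*Step 3: combining the two sides.* Apply Lemma 7 to $(X{\restriction}\xi,\bar Y)$ with these dense sets. We obtain $\delta$, sides $Y_n$, boxes $V_n$, and a decreasing sequence of conditions $p^n\in\mathcal D^n_\delta$.

Put $\sigma_{t_n}=V_n$. A member of $Y_n$ with index $\beta$ forces $\dot\sigma^\beta_{t_i}=V_i$ for all $i\le n$. Each requirement in the definition of a scheme involves finitely many boxes and is absolute. Hence $\sigma$ is a scheme starting with $U$.

Every member of $Y_n$ forces $r\in\dot Q_\xi$. By Lemma 5(a), no $p^n$ forces the opposite. So some $p^n$ forces $r\in\dot Q_\xi$.

Suppose that no $p^n$ lies in any $O_\delta(V_m)$. Then for each $k$, all sufficiently late $p^n$ force that $\dot\rho_\delta$ is defined at $\langle\sigma_t:|t|\le k\rangle$, and they decide its value. These values form an infinite decreasing sequence of ordinals, which is impossible. By openness, there are therefore $m\le n$ with $p^n\in O_\delta(V_m)$. Let $p\in\mathcal D_\delta$ witness this, so that $p{\restriction}\xi=p^n$.

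Choose an index $\beta$ of $Y_n$ with $\operatorname{tp}_\delta(p^n)\in N_\beta$, and let $q^*$ be the corresponding member. Since $Y_n\le Y_m$, by (4) there is $\gamma>\beta$ such that $q^*\le q^\beta_\gamma$ and $q^*$ forces that $V_m$ meets $K_{w_\gamma}$. Define
$$q{\restriction}\xi=q^*,\qquad q(\xi)=r\cup(w_\gamma|V_m).$$
Then $q$ is a condition below $q_\gamma$.

Below coordinate $\xi$, the types $\operatorname{tp}_\delta(p)$ and $\operatorname{tp}_\gamma(q)$ match by (3) and Lemma 5(b). At coordinate $\xi$, the root of $p$ extends $r$, because $p(\xi)\le r$ and $\operatorname{dom}r\subseteq\delta$. The moving box of $q$ is $V_m$, which is related to every value of $p(\xi)$. So the types match, and $(**)_{\xi+1}$ holds. ∎

### 5.3 Proofs of Theorems 4 and B

*Proof of Theorem 4.* Suppose $p^*\in P_\lambda$ forces that $\dot Z$ is infinite and almost contained in every $\dot T_\alpha$. For $\delta\in C$ with $p^*\in N_\delta$, add to $p^*$ the tower index $\delta$ with the empty set. These conditions form a side $X$, and $(X,X)$ is a pair.

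Apply Lemma 6 to the second side and thin out. We obtain a pair and a fixed $m$ such that each member $q_\gamma$ of the second side forces $\dot Z\setminus m\subseteq\dot T_\gamma$.

Now apply Lemma 6 to the first side. We obtain a stronger pair $(X',Y')$ in which each member $p_\delta$ of $X'$ forces $k\in\dot Z$ for some $k\in s^{p_\delta}_\delta\setminus m$. Fix such $\delta$ and $k$ with $\operatorname{tp}Y'\in N_\delta$.

The two types have the same $n$, which exceeds $k$, and their marked sets are disjoint. So every member $q_\gamma$ of $Y'$ forces $k\notin\dot T_\gamma$, and hence $k\notin\dot Z$. Thus $p_\delta$ is incompatible with every member of $Y'$, contradicting Lemma 5(a). ∎

*Proof of Theorem B.* Using $2^{\aleph_1}=\aleph_2$, let the usual bookkeeping list all names for instances of BA and LB along the iteration. CH holds at each intermediate stage, so Lemma 2 supplies an adequate $E_\xi$ for the current instance with $\mathrm{Cl}(E_\xi)$ ccc. If the current name does not denote an instance, take $E_\xi=\emptyset$.

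By the ccc, every instance in the final model appears at an intermediate stage. By Lemma 3(b), it receives the required map. So BA and LB hold. Theorem 4 gives $\mathfrak p=\aleph_1$. ∎

## 6. Proof of Theorem C

### Part 1

We use the parity argument of [S1]. Let $A,B\subseteq2^\omega$ be $\aleph_1$-dense. Put $A'=\{s^\frown a:s\in\omega^{<\omega},\ a\in A\}$. Let $B'$ be the set of eventually $\{0,1\}$-valued $y\in\omega^\omega$ with $(y\bmod2)\in B$. Both sets are $\aleph_1$-dense in $\omega^\omega$.

Take a Lipschitz $f$ with $f[A']=B'$. The maps $f_s(x)=f(s^\frown x)\bmod2$ are Lipschitz, and $B=\bigcup_sf_s[A]$. ∎

### Part 2

*Claim.* Under either open coloring axiom, if $X,Y\subseteq\omega^\omega$ have size $\aleph_1$, then some Lipschitz partial map from $X$ to $Y$ has uncountable range.

Suppose $X\times Y=\bigcup_nR_n$. For each $y\in Y$, some section $R_n^y$ has two points. Hence there are $n$, $k$, distinct $s,s'\in\omega^k$, and uncountably many $y$ agreeing below $k$, such that $R_n^y$ meets both $[s]$ and $[s']$. This $R_n$ has uncountable range, and it contains two points with $x\ne x'$, $y\ne y'$ and $\Delta(x,x')\le\Delta(y,y')$.

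So the Lipschitz graph on $X\times Y\times\{1\}$ is not countably chromatic, and $\mathsf{OCA}_T$ gives an uncountable clique. Under $\mathsf{OCA}_{ARS}$, take the $R_n$ homogeneous for the clopen partition according to whether $\Delta(x,x')\le\Delta(y,y')$ (compare [G]). The set $R_n$ found above is then the graph of a Lipschitz map. This proves the claim.

Now fix an instance $(A,B,D)$ of LB, and enumerate $B$ injectively as $\{b_\alpha:\alpha<\omega_1\}$. With $e_\beta$ as in Section 2, let $c_\beta(k)\in\omega$ code the finite sequence
$$\langle b_{e_\beta(n)}{\restriction}(k+1):n\le k\rangle.$$
The reals $c_\beta$ are distinct. Put $Y=\{c_\beta:\beta<\omega_1\}$. The map $\pi_n(c_\beta)=b_{e_\beta(n)}$ is Lipschitz on $Y\cap[t]$ for each $t\in\omega^{n+1}$.

For each $m$, the claim gives a Lipschitz partial map $h_m$ from $\{a\in A:a(0)=m\}$ to $Y$ with uncountable range. That range contains $c_\beta$ for cofinally many $\beta$. So for each $m$, the ranges of the countably many Lipschitz maps $(\pi_n{\restriction}[t])\circ h_m$ cover $B$.

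Restrict each of these maps to an injection onto the part of its range outside $D$, and let $E'$ be the union of all the resulting graphs. Then $E=(A\times D\times\{0\})\cup(E'\times\{1\})$ is adequate, and it is a countable union of cliques $F_j$.

The poset $\mathrm{Cl}(E)$ is $\sigma$-centered. Indeed, for a finite clique, record pairwise related cells around its points and, for each point, an index $j$ with that point in $F_j$. Any union of cliques with the same record is a clique.

By Bell's theorem [Be], $\mathfrak p>\aleph_1$ gives a filter meeting any $\aleph_1$ dense subsets of a $\sigma$-centered poset. By Lemma 1 we obtain a clique in $E$ meeting every line. ∎

### Part 3

We adapt the method of increasing sets from [AS]. Call tuples $\bar x,\bar y\in(2^\omega)^n$, for $n\geq1$, *in step* if $\Delta(x_i,y_i)$ is finite and independent of $i$. This is an open relation.

For $X\subseteq2^\omega$, a *family* is an uncountable set of pairwise disjoint injective tuples from $X$, all of one length. Call $X$ *synchronous* if every family has two members in step.

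**(i) A set of $\aleph_1$ Cohen reals is synchronous.** Suppose $p$ forces that $\dot{\mathcal F}$ is a counterexample. Choose $p_\alpha\le p$ and pairwise disjoint tuples of indices $\bar\nu_\alpha$, for $\alpha<\omega_1$, such that $p_\alpha$ forces the corresponding tuple of Cohen reals into $\dot{\mathcal F}$. We may assume that $p_\alpha$ assigns sequences of a common length to the indices in $\bar\nu_\alpha$.

The $\Delta$-system lemma gives compatible $p_\alpha,p_\beta$, with both tuples outside the root, that assign the same sequences along $\bar\nu_\alpha$ and $\bar\nu_\beta$. Append $0$ along the first tuple and $1$ along the second. This forces two members of $\dot{\mathcal F}$ to be in step.

**(ii) Synchronicity is preserved at limit stages of finite support ccc iterations.** At countable cofinality, a counterexample would have an uncountable subfamily in an earlier model.

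At uncountable cofinality, the closure $K$ of a counterexample is coded in an earlier model. By openness, no two members of $K$ are in step. No countable set meets all the injective tuples in $K\cap X^n$. So a maximal disjoint set of such tuples, chosen in the earlier model, is a counterexample there.

**(iii) Suppose $X$ is synchronous and some condition of a ccc poset $Q$ forces that it is not. Then some ccc poset preserves synchronicity and adds an uncountable antichain to $Q$.**

Choose $q_\alpha\in Q$ and pairwise disjoint tuples $\bar x_\alpha$ of one length, for $\alpha<\omega_1$, such that $q_\alpha$ forces $\bar x_\alpha$ into a fixed name for a counterexample. If $\bar x_\alpha$ and $\bar x_\beta$ are in step, then $q_\alpha$ and $q_\beta$ are incompatible. Let $R$ be the poset of finite subsets of $\omega_1$ whose tuples are pairwise in step.

Consider conditions $r_\xi\in R$ and pairwise disjoint tuples $\bar y_\xi$ from $X$, for $\xi<\omega_1$. Thin the $r_\xi$ to a $\Delta$-system. Let $\bar z_\xi$ list without repetition the entries of $\bar y_\xi$ and of the $\bar x_\alpha$ for non-root $\alpha\in r_\xi$. Thin out so that the $\bar z_\xi$ are pairwise disjoint and arise by the same pattern. Also arrange that, for a fixed $k$, the distinct reals involved in $r_\xi$ differ below $k$, and corresponding reals for different $\xi$ agree below $k$.

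Choose $\bar z_\xi,\bar z_\eta$ in step. Then $\bar y_\xi,\bar y_\eta$ are in step, and so are corresponding non-root tuples of $r_\xi$ and $r_\eta$. Tuples in different positions are in step by the choice of $k$. Hence $r_\xi\cup r_\eta\in R$.

Omitting the $\bar y_\xi$ shows that $R$ is ccc. Taking $r_\xi$ to force $\bar y_\xi$ into a putative counterexample shows that $R$ preserves synchronicity. Since $R$ is ccc and contains all singletons, some condition forces the union of the generic filter to be uncountable. Below that condition, $R$ adds the required antichain.

**The model.** Start from GCH and add a set $X$ of $\aleph_1$ Cohen reals. Then run the usual finite support iteration of length $\omega_2$ for MA, with one change: whenever the proposed ccc poset could destroy synchronicity, force with the poset from (iii) instead.

A poset of size $\aleph_1$ that is ccc in the final model was never replaced. So $\mathsf{MA}+2^{\aleph_0}=\aleph_2$ holds, and $X$ remains synchronous.

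The sets $B=X$ and $A=\{s^\frown x:s\in2^{<\omega},\ |s|\ge1,\ x\in X\}$ are $\aleph_1$-dense. Suppose $B=\bigcup_nf_n[A]$ with each $f_n$ Lipschitz. For some $n$ and some nonempty $s$, the map $g(x)=f_n(s^\frown x)$ from $X$ to $X$ has uncountable range.

For $x\ne y$ we have $\Delta(gx,gy)>\Delta(x,y)$, so $g$ has at most one fixed point. We can therefore choose uncountably many pairwise disjoint injective pairs $(x,g(x))$. No two of them are in step, contradicting synchronicity. ∎
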